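\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, fullpage}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newtheorem{corollary}{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\ev}{\mathrm{ev}}
\newenvironment{proof}{\noindent\textbf{Proof}}{\hfill$\Box$\medskip}

\begin{document}
\title{Polynomial Thresholds for Combinatorial Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cameron, Gadouleau and Riis proved that every graph has a combinatorial representation over all sufficiently large alphabets. They asked how large the alphabet must be, and whether the same holds for hypergraphs. We show that every family of $r$-subsets of an $n$-set is representable over every alphabet of size at least $n^{Cr^2}$, where $C$ is an absolute constant. For graphs with $n$ large, we prove that size $n^{9.27}$ suffices, and $n^{8.27}$ if the size is odd. In particular, there are at least $q^{1/9.27}$ mutually orthogonal Latin squares of every large order $q$, which improves the exponents $1/14.8$ of Beth and $1/14.3$ of Lu.
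\end{abstract}

\section{Definition and results} \label{sec:definition}

We recall the definition from~\cite{CGR}, writing the functions of a representation as the columns of a table.

\begin{definition}
Let $E=\{1,\ldots,n\}$ and let $\mathcal{B}$ be a family of $r$-subsets of $E$, where $2\le r<n$. A \emph{word} over an alphabet $A$ of size $q$ is an element of $A^n$. A \emph{representation} of $(E,\mathcal{B})$ over $A$ is a list of $q^r$ words whose restrictions to an $r$-set $c$ of columns are all distinct if and only if $c\in\mathcal{B}$.
\end{definition}

\begin{example}
A representation of the uniform matroid $U_{r,n}$ is an orthogonal array of strength $r$ and index one. We simply call it an \emph{array of order $q$}. If $x_1,\ldots,x_n$ are distinct elements of a finite field, the words $(f(x_1),\ldots,f(x_n))$ with $\deg f<r$ form an array. For $r=2$, an array exists exactly when $N(q)\ge n-2$, where $N(q)$ is the largest number of mutually orthogonal Latin squares of order $q$.
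\end{example}

Theorem~3 of~\cite{CGR} states that a graph is representable over all large alphabets, with no bound on the threshold; see also~\cite{LMMW}. That paper ends by asking for the threshold and for an extension to $r>2$. We prove the following.

\begin{theorem} \label{th:all}
There is an absolute constant $C$ such that every family of $r$-subsets of an $n$-set is representable over every alphabet of size $q\ge n^{Cr^2}$.
\end{theorem}

\begin{theorem} \label{th:graph}
For all sufficiently large $n$, every graph on $n$ vertices is representable over every alphabet of size $q\ge n^{9.27}$, and over every alphabet of odd size $q\ge n^{8.27}$. Moreover, $N(q)\ge q^{1/9.27}$ for all large $q$, and $N(q)\ge q^{1/8.27}$ for all large odd $q$.
\end{theorem}

\paragraph{Remark 1.} An array of order $q\ge2$ has $q\ge n-r+1$~\cite{Bush}. Hence, for fixed $r$, the threshold for the worst family is $n^{\Theta(1)}$.

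\paragraph{Remark 2.} The complete graph has a long history. Chowla, Erd\H{o}s and Straus~\cite{CES} showed that $N(q)$ grows at least like a power of $q$. The exponent was raised to $1/17$ by Wilson~\cite{Wil}, to $1/14.8$ by Beth~\cite{Beth} and to $1/14.3$ by Lu~\cite{Lu}; we know of no better one. Like these authors, we combine a recursive construction with a sieve. Our gain comes from two algebraic ingredients, Propositions~\ref{prop:add} and~\ref{prop:delete}, which remove the need for arrays of two consecutive orders.

\paragraph{Remark 3.} Arrays of large order with $r\ge3$ were constructed by Blanchard~\cite{Bla}. Representability of every family over all large alphabets can be deduced from Keevash's partite decomposition theorem~\cite[Theorem 1.7]{K2} and Proposition~\ref{prop:replace} below, but the hypotheses of that theorem require $q$ to be at least doubly exponential in $n$. For Steiner systems with blocks of size $n$, the threshold in~\cite{K3} is $\exp(n^{O(r)})$. The new feature of Theorem~\ref{th:all} is the polynomial bound, which to our knowledge was not known even for $U_{3,n}$.

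\section{Reduction to the uniform matroid} \label{sec:reduction}

A \emph{subarray of order $s$} of an array is a set of $s^r$ of its words which uses only $s$ symbols in each column. Say that an array is \emph{rich} if, for some prime $p>n$, it has $\binom nr$ subarrays of order $p^2$, no two of which share a word.

\begin{proposition} \label{prop:replace}
If there is a rich array of order $q$, then every family of $r$-subsets of $E$ is representable over an alphabet of size $q$.
\end{proposition}

\begin{proof}
We first represent $U_{r,n}\setminus\{c\}$ over $\F_{p^2}$. Choose distinct $x_i\in\F_p$, translated so that $\sum_{i\in c}x_i=0$, and $\theta\in\F_{p^2}\setminus\F_p$. Put $y_i=x_i$ for $i\in c$ and $y_i=x_i+\theta$ otherwise. Evaluate at $y_1,\ldots,y_n$ all polynomials in the span of $1,x,\ldots,x^{r-2},x^r$. Restriction to an $r$-set $c'$ fails to be injective exactly when $\prod_{i\in c'}(x-y_i)$ lies in this span, that is, when $\sum_{i\in c'}y_i=0$. The coefficient of $\theta$ in this sum is $|c'\setminus c|<p$, so the sum vanishes exactly when $c'=c$.

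Now assign a different subarray to each $c\notin\mathcal{B}$, and replace it by a representation of $U_{r,n}\setminus\{c\}$ on the same symbols. This creates a repetition on $c$ and does not change the restrictions to any other $r$-set.
\end{proof}

The product of arrays of orders $p$ and $p^2$ is rich, since $p^r\ge\binom nr$. Thus a single small alphabet serves for all ranks.

\begin{corollary} \label{cor:cube}
For every prime $p>n$, every family of $r$-subsets of $E$ is representable over an alphabet of size $p^3$.
\end{corollary}

\section{Graphs} \label{sec:graphs}

In this section $r=2$. An \emph{$(m,w)$-array} is a set of words over a disjoint union $M\cup W$, with $|M|=m$ and $|W|=w$, such that any two columns contain no pair from $W\times W$ and every other pair exactly once. This is an incomplete transversal design with \emph{hole} $W$. Filling the hole with an array of order $w$ gives an array of order $m+w$.

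Call a positive integer $t$ \emph{rough} if it has no prime factor $\le n$. In that case the words $(\alpha+\sigma i)_{1\le i\le n+1}$, for $\alpha,\sigma\in\mathbb{Z}_t$, form an array of order $t$ with $n+1$ columns.

\subsection{Constructions}

The first construction is a standard weighted form of Wilson's~\cite{Wil,BvR}.

\begin{proposition} \label{prop:inflate}
If $t$ is rough and there is an $(m,w_z)$-array for each $z\in\mathbb{Z}_t$, then there is an $(mt,\sum_z w_z)$-array. It consists of $t$ copies of each of the given arrays.
\end{proposition}

\begin{proof}
Take disjoint holes $W_z$ and an array of order $t$ with $n+1$ columns. For each of its words $(y_1,\ldots,y_n,z)$, take a copy of the $(m,w_z)$-array with symbols $(\{y_i\}\times M)\cup W_z$ in column $i$. A pair of symbols not both in $\bigcup_z W_z$ prescribes two entries of $(y_1,\ldots,y_n,z)$, and so occurs in exactly one copy.
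\end{proof}

For the next three propositions, let $p\ge n$ be an odd prime and put $k=(p-1)/2$. Fix distinct $x_1,\ldots,x_n\in\F_p$, and let $S=\{1,\ldots,k\}$, so that $\F_p^*$ is the disjoint union of $S$ and $-S$. Our first ingredient takes the form of a quasi-difference matrix; see~\cite{CD} for this method.

\begin{proposition} \label{prop:add}
There is a $(p^2,k)$-array.
\end{proposition}

\begin{proof}
Let $M=\F_p^2$ and $W=\{\infty_s:s\in S\}$. The \emph{slope} of a word $v$ in columns $i,j$ is $(v_j-v_i)/\delta$, where $\delta=x_j-x_i$; it is defined when $v_i,v_j\in M$. For $y\in\F_p$ and $s\in S$, consider the word with entries
\[
v_i=\bigl(s(x_i-y)^2,\ s^2(x_i-y)^3\bigr).
\]
Its slope in columns $i,j$ is
\begin{equation} \label{eq:slope}
\left(e,\ \frac{3e^2+(s\delta)^2}{4}\right),\qquad\mbox{where } e=s(x_i+x_j-2y).
\end{equation}
As $s$ runs through $S$, $(s\delta)^2$ runs once through the non-zero squares. For fixed $s$, the map $y\mapsto e$ is bijective. So these words have each element of
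\[
D=\{(e,e'):4e'-3e^2\mbox{ is a non-zero square}\}
\]
as a slope exactly once.

Whenever $y=x_i$, replace the entry $v_i$ by $\infty_s$. In columns $i,j$ we lose the slopes with $y\in\{x_i,x_j\}$. These have $e=\pm s\delta$, so by (\ref{eq:slope}) they form the set $D_0=\{(e,e^2):e\ne0\}$. Neither $D$ nor $D_0$ depends on $i,j$. We therefore add the words $(x_1z,\ldots,x_nz)$, of slope $z$, for all $z\in(M\setminus D)\cup D_0$. Now every slope occurs once in any two columns. Each $\infty_s$ occurs once in each column, and no word has two entries in $W$. The translates of these words by the elements of $M$, with $W$ fixed, form the required array.
\end{proof}

\begin{proposition} \label{prop:delete}
There are a $(p(p-1),p)$-array and a $(p(p-1),k)$-array.
\end{proposition}

\begin{proof}
The first is obtained by removing a subarray of order $p$ from the product of two arrays of order $p$.

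For the second, let $M=\F_p^*\times\F_p$. For a non-zero polynomial $a=\alpha+\sigma x$ and $e\in\F_p$, let the \emph{class} $C(a,e)$ consist of the $p$ words with entries
\[
(a_i,b_i)=\bigl(a(x_i),\ \sigma x_i^2+ex_i+\beta\bigr),\qquad\beta\in\F_p,
\]
where an entry with $a(x_i)=0$ is left blank. These words cover every pair from $M\times M$ once in any two columns. Discard all the classes with $e=0$. The pairs which become uncovered in columns $i,j$ are those with
\begin{equation} \label{eq:lost}
b_j-b_i=(a_j-a_i)(x_i+x_j).
\end{equation}

The remaining classes with a blank in column $i$ are $C(\sigma(x-x_i),-\gamma)$, for $\sigma,\gamma\in\F_p^*$, and they have no other blank. If $\gamma\sigma\in S$, fill the blank with
\[
(a_i,b_i)=(\gamma,\ \sigma x_i^2+\gamma x_i+\beta).
\]
Then $b_j-b_i=(\sigma(x_j-x_i)-\gamma)(x_i+x_j)$ for all $j\ne i$, which is (\ref{eq:lost}). The entries inserted in column $i$ thus cover, once each, the pairs satisfying (\ref{eq:lost}) with $a_ia_j/(x_j-x_i)\in S$. Those inserted in column $j$ cover the ones with $a_ia_j/(x_j-x_i)\in-S$. So all pairs from $M\times M$ are again covered once.

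For each $i$ and $\sigma$, exactly $k$ classes still have a blank. Fill them with the $k$ symbols of $W$, one symbol for each class. A symbol of $W$ in column $i$ and a symbol $(a_j,b_j)$ in column $j$ determine in turn $\sigma$, the class and $\beta$. Hence this pair also occurs once.
\end{proof}

Together, the two ingredients allow us to change the size of a hole by the coprime amounts $k$ and $k+1$.

\begin{proposition} \label{prop:weights}
Let $p\ge2n$ and $m=(p-1)p^2$. Then there exist
\begin{enumerate}
\item an $(m,p^2+jk)$-array containing a subarray of order $p^2$, for each $0\le j\le n$;
\item an $(m,p^2-k-1)$-array.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Let $|H|=p^2$. For each non-zero $a=\alpha+\sigma x$, take an array of order $p^2$ with symbols $\{a(x_i)\}\times H$ in column $i$. Their union is an $(m,p^2)$-array with hole $\{0\}\times H$. Choose $j$ elements $y\in\F_p\setminus\{x_1,\ldots,x_n\}$. For each of them, replace the arrays belonging to the polynomials $\sigma(x-y)$, $\sigma\ne0$, by $(p^2,k)$-arrays with a common new hole $W_y$. These polynomials take each non-zero value once at each $x_i$. We thus obtain an array with hole $(\{0\}\times H)\cup\bigcup_yW_y$. The subarray belonging to $a=1$ is untouched.

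2. Apply Proposition~\ref{prop:inflate} with $t=p$ to the arrays of Proposition~\ref{prop:delete}, with one hole of size $k$ and $p-1$ holes of size $p$.
\end{proof}

\subsection{Choice of the parameters}

We use two standard consequences of sieve theory, valid for all large $n$.
\begin{itemize}
\item[(S1)] Forbid at most one residue class modulo $2$, and at most two modulo each odd prime $\ell\le n$. Then every interval of at least $n^{4.267}$ integers contains an integer in none of these classes. This is the Diamond--Halberstam--Richert sieve in dimension two, whose sifting limit is $4.266\ldots$~\cite{DH}.
\item[(S2)] There are $\gg n/\log^2n$ primes $p\equiv3\pmod4$ in $[2n,4n]$ for which $(p-1)/2$ has no prime factor below $n^{1/5}$. This is the linear sieve combined with the Bombieri--Vinogradov theorem~\cite{HR}.
\end{itemize}
An integer $q\le n^{10}$ has at most $50$ prime factors $\ge n^{1/5}$, and each of them divides $p-1$ for $O(n^{4/5})$ values of $p\le 4n$. So (S2) gives a prime $p\in[2n,4n]$ such that $k=(p-1)/2$ is odd and coprime to $q$. We call such a prime \emph{suitable} for $q$.

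\paragraph{Proof of Theorem~\ref{th:graph}} Let $n$ be large. We first construct a rich array of every odd order $q$ with $n^{8.268}\le q\le n^{10}$. Take $p$ suitable for $q$, so that $\gcd(q,p-1)=1$, and put $m=(p-1)p^2$. The interval
\[
\frac{q}{p^3+nk/2}\le t\le\frac{q}{p^3}
\]
has length $\gg q/n^4$. We want both $t$ and $u=q-mt$ to be rough. A prime $\ell\le n$ dividing $p-1$ never divides $u$, so it forbids only one class for $t$; this includes $\ell=2$. Any other prime $\ell\le n$ forbids at most two classes. By (S1), such a $t$ exists.

Put $z=q-p^3t$, so that $0\le z\le nkt/2$. Write $z=yk-h(k+1)$ with $0\le h<k$. Since $t\gg n^5$, we have
\[
0\le y\le nt/2+k+1\le n(t-h).
\]
Apply Proposition~\ref{prop:inflate} to $h$ arrays from part~2 of Proposition~\ref{prop:weights}, and $t-h$ arrays from part~1 whose values of $j$ sum to $y$. The hole has size $p^2t+z=u$, and can be filled because $u$ is rough. The resulting array has order $q$. It has $t(t-h)\ge\binom n2$ disjoint subarrays of order $p^2$, so it is rich.

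Next, let $q$ be even, with $n^{9.269}\le q\le n^{10}$, and take $p$ suitable for $q$. The integers $t\equiv q\pmod k$ with
\[
\frac{q}{p^2+k}\le t\le\frac{q}{p^2+k/2}
\]
form a progression with $\gg q/n^4$ terms, all coprime to $k$. By (S1), applied to the index of the term, one of them is rough. Put $u=q-p^2t$. Then $u$ is odd and $kt/2\le u\le kt$. Also $k\mid u$, since $p\equiv1\pmod k$. Propositions~\ref{prop:inflate} and~\ref{prop:add}, with holes of sizes $0$ and $k$, give a $(p^2t,u)$-array. As $u\gg q/n$, the odd case provides a rich array with which to fill the hole.

Finally, given any large $q$, apply the above with $n'=\lfloor q^{1/9.269}\rfloor$ columns if $q$ is even, and $n'=\lfloor q^{1/8.268}\rfloor$ columns if $q$ is odd. Then $N(q)\ge n'-2$, and by Proposition~\ref{prop:replace} every graph on $n'$ vertices is representable. Smaller graphs are obtained by deleting columns. $\Box$

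\section{Families of arbitrary rank} \label{sec:rank}

A \emph{tuple} is a function from a subset of $E$ to the alphabet, viewed as a set of \emph{entries} $(i,a)$. An \emph{edge} is a tuple with $r$ entries. For a word $B$, let $\partial B$ be the formal sum of its $\binom nr$ edges $B|_c$. We extend $\partial$ linearly, and identify a set or list with the sum of its members. A \emph{decomposition} of a set $\Gamma$ of edges is a list of words $\Phi$ with $\partial\Phi=\Gamma$. Thus an array is a decomposition of the set of all edges.

Fix a prime $p$ with $n<p\le2n$ and distinct $x_1,\ldots,x_n\in\F_p$. Let $R$ be the space of polynomials over $\F_p$ of degree less than $r$. All implied constants are absolute. Theorem~\ref{th:all} follows from the next proposition, which concerns an alphabet size of our own choosing.

\begin{proposition} \label{prop:caps}
There is an integer $m$ with $n\le m\le n^{O(r^2)}$ and the following property. Let $M$ and $X$ be disjoint sets of sizes $m$ and $r$, and let $\mu:X\to\{0,\ldots,r\}$. Let $\Gamma_\mu$ be the set of edges over $M\cup X$ in which each $a\in X$ occurs at most $\mu(a)$ times. Then $\Gamma_\mu$ has a decomposition. For $\mu=0$, it has one containing a subarray of order $p^2$.
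\end{proposition}

\paragraph{Proof of Theorem~\ref{th:all}} We extend Wilson's construction to higher rank by using multiplicities of roots. If $C$ is large enough, then $z=q/m$ exceeds both $m^4$ and any given constant. By Ingham's theorem~\cite{Ing} there is a prime $t\in[z-z^{2/3},z]$. Then $u=q-mt$ satisfies $0\le u\le z^{11/12}$, so $n+u\le t$. Choose distinct $y_1,\ldots,y_n\in\F_t$ and a set $U$ of $u$ further elements of $\F_t$. Our alphabet is $(\F_t\times M)\cup U$.

For each monic polynomial $g$ of degree $r$ over $\F_t$, let $\mu_g(a)$ be the multiplicity of $a\in U$ as a root of $g$. At most $r$ of these numbers are non-zero. By Proposition~\ref{prop:caps}, we can take a decomposition of $\Gamma_{\mu_g}$ whose symbols in column $i$ are $\{g(y_i)\}\times M$ and the roots of $g$ in $U$.

Consider an edge in which each $a\in U$ occurs $k_a$ times, and let $k=\sum k_a$. It is covered by the decomposition belonging to $g$ exactly when $\prod_a(x-a)^{k_a}$ divides $g$ and $g$ takes prescribed values at $r-k$ of the points $y_i$. The quotient is monic of degree $r-k$, so there is exactly one such $g$. Hence the union of the decompositions is an array of order $q$.

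At least $t^r-ut^{r-1}\ge\binom nr$ of the polynomials have no root in $U$. The array is therefore rich, and Proposition~\ref{prop:replace} applies. $\Box$

\medskip

To prove Proposition~\ref{prop:caps}, we start from a linear array and remove the words which violate $\mu$. The edges left uncovered fall into small pieces. We repair each piece with the help of a few further words of the linear array.

\subsection{Absorbing one piece}

A set $L$ of edges is \emph{balanced} if, for every tuple $\sigma$ with at most $r$ entries, the number $\nu(\sigma)$ of edges of $L$ with domain $c$ which extend $\sigma$ is the same for all $r$-sets $c$ containing the domain of $\sigma$. The next proof adapts the clique exchange of Keevash~\cite[Section 3]{K3} to words.

\begin{proposition} \label{prop:absorb}
Let $L$ be a balanced set of edges over an alphabet of at most $p^r$ \emph{old} symbols. After adjoining \emph{new} symbols, there is a set $\mathcal{A}$ of at most $p^{O(r^2)}$ words such that $L+\partial\mathcal{A}=\partial\mathcal{A}'$ for some list of words $\mathcal{A}'$, and
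\begin{enumerate}
\item[(i)] no two words of $\mathcal{A}$ share an edge;
\item[(ii)] the old entries of each word of $\mathcal{A}$ form a proper subset of an edge of $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A signed decomposition.} Take a new symbol $*$. Writing words as tensor products of their symbols, put
\[
\Phi=\sum_{|\sigma|\le r}\nu(\sigma)\bigotimes_{i=1}^n\phi_i^\sigma,\qquad
\phi_i^\sigma=\begin{cases}[\sigma(i)]-[*]&\mbox{if $\sigma(i)$ is defined},\\ [*]&\mbox{otherwise}.\end{cases}
\]
Restriction to an $r$-set $c$ kills every term for which the domain of $\sigma$ is not inside $c$. What remains is the sum of $\bigotimes_{i\in c}\bigl(([e(i)]-[*])+[*]\bigr)$ over the edges $e\in L$ with domain $c$. Thus $\partial\Phi=L$.

Expand $\Phi$ as a sum of at most $\nu(\emptyset)\sum_{j\le r}2^j\binom nj=p^{O(r^2)}$ terms $\pm B$, treating repeated words as different terms. The old entries of each $B$ lie in an edge of $L$. Since $\partial\Phi\ge0$, we can pair each occurrence of an edge in a negative term with its own occurrence of that edge in a positive term. For each pair, and for each unpaired occurrence, extend the edge to a word by symbols not used before. Write $B^c$ for the word thus assigned to the occurrence $B|_c$.

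\emph{An exchange for each term.} Identify a polynomial with its word of values at $x_1,\ldots,x_n$. The sets $R$ and $x^r+R$ are both arrays over $\F_p$. Each word of $x^r+R$ meets the zero word in at most $r$ entries, and $\Pi_c=\prod_{i\in c}(x-x_i)$ meets it exactly in the columns $c$.

For a term $\pm B$, rename symbols in each column to obtain a copy $(P_0,Q_0)$ of $(R,x^r+R)$ in which $0$ becomes $B$. Let $B_c\in Q_0$ be the image of $\Pi_c$. For each $c$, take another copy $(P_c,Q_c)$ in which $0$ becomes $B_c$ and $\Pi_c$ becomes $B^c$. In each copy, all symbols not prescribed in this way are previously unused; we call them \emph{private} to the term. Put
\[
P_B=P_0\cup\bigcup_c(P_c\setminus\{B_c\}),\qquad
Q_B=\bigl(Q_0\setminus\{B_c\}_c\bigr)\cup\bigcup_cQ_c .
\]
Then $B\in P_B$, all $B^c\in Q_B$, and $\partial P_B=\partial Q_B$. Copy $c$ meets the other copies only inside $B_c$, and a word of $P_c\setminus\{B_c\}$ has fewer than $r$ entries there. So the words of $P_B$ are edge-disjoint, and hence so are those of $Q_B$.

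Moreover, the non-private entries of any of these words other than $B$ lie in a single $B^c$. This is clear for words from copy $c$. For words from copy $0$, it holds because they have at most $r$ entries in $B$.

\emph{The set $\mathcal{A}$.} Let $\mathcal{A}$ consist of $P_B\setminus\{B\}$ for the positive terms and $Q_B\setminus\{B^c\}_c$ for the negative terms. Then
\[
L+\partial\mathcal{A}=\partial\Bigl(\sum_{B\ \mathrm{positive}}Q_B+\sum_{B\ \mathrm{negative}}\bigl(P_B-B-\sum_cB^c\bigr)\Bigr).
\]
Each subtracted $B$ lies in $P_B$, and each subtracted $B^c$ cancels against the positive term paired with it. This gives $\mathcal{A}'$. Each term contributes at most $(1+\binom nr)p^r$ words to $\mathcal{A}$.

The old entries of a word of $\mathcal{A}$ lie in some $B^c$ of its term, and so in $B|_c$. They cannot fill this edge, which is covered only by $B$ in $P_B$ and only by $B^c$ in $Q_B$. This proves (ii).

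For (i), suppose that words of $\mathcal{A}$ from different terms $B,B'$ share an edge $e$. Then $e$ has no private entry, so $e\subseteq B^c\cap B'^{c'}$ for some $c,c'$. Neither term is negative, since in $Q_B$ the edges of $B^c$ are covered only by $B^c$. Two positive occurrences are never paired, so $B^c\cap B'^{c'}\subseteq B|_c$. Hence $e=B|_c$, which we have just excluded.
\end{proof}

\subsection{Absorbing all the pieces}

We now move the words of $\mathcal{A}$ into a linear array by translating subarrays. This idea appears in Keevash's cascades~\cite{K1} and in Potapov's embeddings into MDS codes~\cite{Pot}. Here each translation involves at most $r$ vectors, which keeps the cost polynomial in $n$.

\paragraph{Proof of Proposition~\ref{prop:caps}} Let $s=p^{O(r^2)}$ be $p^{r+r^2}$ times the bound on $|\mathcal{A}|$ in Proposition~\ref{prop:absorb}. Let $V$ be the smallest vector space over $\F_p$ whose size $v$ satisfies
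\begin{equation} \label{eq:v}
v\ge16s^2nrp^{r^2}.
\end{equation}
Put $m=v-r$ and identify $M\cup X$ with $V$. The polynomials of degree less than $r$ with coefficients in $V$, evaluated at $x_1,\ldots,x_n$, form an array $\mathcal{T}=R\otimes V$. Call a tuple \emph{good} if each $a\in X$ occurs in it at most $\mu(a)$ times, and \emph{bad} otherwise.

\paragraph{Step 1: the pieces.} By Lagrange interpolation, the symbols in any $r$ columns of a word of $\mathcal{T}$ have the same affine span in $V$ as the whole word. For each flat $F$ spanned by a bad word of $\mathcal{T}$, let $L_F$ be the set of good edges of the bad words of $\mathcal{T}$ with span $F$. Then
\begin{equation} \label{eq:split}
\Gamma_\mu=\partial\{\mbox{good words of }\mathcal{T}\}+\sum_FL_F .
\end{equation}
The set of all good edges with span $F$ is invariant under permutations of the columns, and is therefore balanced. We obtain $L_F$ from it by subtracting $\partial T$ for each good $T\in\mathcal{T}$ with span $F$. So $L_F$ is balanced too. As $|F|\le p^{r-1}$, Proposition~\ref{prop:absorb} gives a set $\mathcal{A}_F$.

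It suffices to find pairwise disjoint sets $\mathcal{S}_F$ of good words of $\mathcal{T}$ such that
\begin{equation} \label{eq:repair}
L_F+\partial\mathcal{S}_F=\partial\Psi_F\quad\mbox{for some list of words $\Psi_F$}.
\end{equation}
Indeed, by (\ref{eq:split}), the lists $\Psi_F$ and the unused good words of $\mathcal{T}$ then decompose $\Gamma_\mu$.

\paragraph{Step 2: a random repair.} Fix $F$. Label each new entry occurring in $\mathcal{A}_F$ by an independent uniform element of $V$, and each old entry by its own symbol. Replacing entries by their labels preserves identities between formal sums, even if some labels coincide. Write $B_i$ for the label in column $i$ of $B\in\mathcal{A}_F$. For each $B$, choose $f\in\mathcal{T}$ and $b\in V$ uniformly and independently, and put
\[
\varepsilon_i=B_i-f(x_i)-x_i^rb .
\]
For $g\in R$, let $K=K(g)=\{i:g(x_i)=x_i^r\}$, so that $|K|\le r$. For $h=(h_i)\in R^K$, put
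\begin{equation} \label{eq:T}
T(B,g,h)=f+gb+\sum_{i\in K}h_i\varepsilon_i\in\mathcal{T}.
\end{equation}
Let $\mathcal{S}_F$ be the list of all these words. It has at most $s$ members.

We check (\ref{eq:repair}). Define $\pi:\F_p^n\to V^n$ by sending a symbol $z$ in column $i$ to $B_i$ if $z=x_i^r$, and to $f(x_i)+zb$ otherwise. For $g\in R$, the word $\pi(g)$ is $f+gb$ with $\varepsilon_i$ added in each column $i\in K$. On any $r$ columns, a unit vector agrees with a polynomial in $R$. Translating each $h_i$ by the appropriate polynomial gives
\[
\sum_h\partial T(B,g,h)=\sum_h\partial\Bigl(\pi(g)+\sum_{i\in K}h_i\varepsilon_i\Bigr),
\]
and the words on the right include $\pi(g)$. Next,
\[
\sum_{g\in R}\partial\pi(g)=\sum_{g\in x^r+R}\partial\pi(g),
\]
and the words on the right include $\pi(x^r)=B$. So $\mathcal{S}_F$ has the same image under $\partial$ as a list containing $\mathcal{A}_F$. Proposition~\ref{prop:absorb} now gives (\ref{eq:repair}).

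\paragraph{Step 3: the distribution of one word.} A linear functional $\lambda$ on $R$ extends to a map $\mathcal{T}\to V$. Write $\ev_i$ for evaluation at $x_i$; any $r$ of these functionals are independent. Fix $T=T(B,g,h)$, and let $\Lambda$ be the space of functionals $\lambda$ for which $\lambda(T)$ does not depend on the random choices. By (\ref{eq:T}), $T$ is a constant plus a combination, with coefficients in $R$, of independent uniform elements of $V$. It is therefore uniform among the $v^{r-\dim\Lambda}$ words of $\mathcal{T}$ with the given values on $\Lambda$.

Let $\sigma$ be the tuple of old entries of $B$, and $I$ its domain. By (ii), $\sigma$ is good and $|I|<r$. If $\lambda\in\Lambda$, then $\lambda(T)$ does not depend on $f$, which forces $\lambda=\sum_{i\in K}\lambda(h_i)\ev_i$. The terms in $b$ then cancel, and $\lambda(T)=\sum_{i\in K}\lambda(h_i)B_i$. This is constant only if $\lambda(h_i)=0$ for all $i\notin I$. Hence
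\begin{equation} \label{eq:Lambda}
\Lambda\subseteq\langle\ev_i:i\in I\rangle,\quad\mbox{and}\quad\lambda(T)=\lambda(T_1)\mbox{ whenever }\lambda\in\Lambda,\ \sigma\subseteq T_1\in\mathcal{T}.
\end{equation}
In particular, each entry of $T$ either belongs to $\sigma$ or is uniform. So $T$ is bad with probability at most $nr/v$.

\paragraph{Step 4: coincidences within one list.} We claim that two members $T,T'$ of $\mathcal{S}_F$ with different indices are equal with probability at most $1/v$.

Suppose that they have the same $B$. The vectors $b,\varepsilon_1,\ldots,\varepsilon_n$ are independent and uniform, because $b$, the values $f(x_i)$ for $i\in I$, and the labels $B_i$ for $i\notin I$ are. The difference $T-T'$ is a combination of these vectors with coefficients in $R$, not all zero, and the claim follows.

Suppose that they come from different words $B,B'$. If either depends on its own $f$, condition on all the other choices and the claim follows again. Otherwise $|K|=r$ and the $h_i$ are the Lagrange polynomials on $K$. Then $T$ interpolates the labels of an edge $e\subseteq B$, and likewise $T'$ interpolates those of an edge $e'\subseteq B'$. By (i), $e\ne e'$. There are two cases.
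\begin{itemize}
\item One of the edges has a new entry which is not in the other. Its label agrees with the other word with probability $1/v$.
\item All entries in the symmetric difference are old. Take one in $e'\setminus e$, say in column $j$. If $j\in K$, then $T$ has a different old symbol there. If $j\notin K$, then $T(x_j)$ is a combination of the labels of $e$ with all coefficients non-zero. It is uniform, since $e$ has a new entry by (ii).
\end{itemize}
This proves the claim. By (\ref{eq:v}), the list $\mathcal{S}_F$ consists of distinct good words with probability at least $1-(s^2+snr)/v\ge1/2$.

\paragraph{Step 5: coincidences between lists.} Fix $T_0\in\mathcal{T}$ and a space $\Lambda$. Suppose that some member $T$ of $\mathcal{S}_F$ with this $\Lambda$ equals $T_0$ with positive probability. By (ii), its tuple $\sigma$ lies in a bad word $T_1\in\mathcal{T}$ with span $F$. As $\sigma$ is good, $T_1(x_j)\in X$ for some $j\notin I$. By (\ref{eq:Lambda}), $\ev_j\notin\Lambda$, and $T_1$ agrees with $T_0$ on $\Lambda$. This leaves at most $nrv^{r-1-\dim\Lambda}$ choices for $T_1$, and hence for $F$. Each such $F$ has at most $s$ such members, and each of them equals $T_0$ with probability $v^{\dim\Lambda-r}$. There are at most $p^{r^2}$ spaces $\Lambda$, so
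\begin{equation} \label{eq:load}
\sum_F\Pr(T_0\in\mathcal{S}_F)\le snrp^{r^2}/v .
\end{equation}

Now choose the lists independently, each conditioned on consisting of distinct good words. This at most doubles the bound (\ref{eq:load}). For $F\ne F'$, let $Z_{F,F'}$ be the event that $\mathcal{S}_F$ meets $\mathcal{S}_{F'}$. For every $F$,
\[
\sum_{F'\ne F}\Pr(Z_{F,F'})\le2s^2nrp^{r^2}/v\le1/8 .
\]
The event $Z_{F,F'}$ is independent of the collection of events involving neither $F$ nor $F'$. The probabilities of the remaining events, including itself, sum to at most $1/4$. The Lov\'asz local lemma~\cite[Lemma 5.1.1]{AS}, with weights $2\Pr(Z_{F,F'})$, shows that the lists can be chosen pairwise disjoint. Thus $\Gamma_\mu$ has a decomposition.

Finally, there are at most $nrv^{r-1}$ bad words in $\mathcal{T}$, and at most as many flats $F$. So we have removed at most $(s+1)nrv^{r-1}<v^r/p^{2r}$ words from $\mathcal{T}$. For a $2$-dimensional subspace $V_0$ of $V$, the $v^r/p^{2r}$ cosets of $R\otimes V_0$ are disjoint subarrays of order $p^2$. At least one of them is untouched. $\Box$

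\section{Conclusion} \label{sec:conclusion}

The threshold for representability is polynomial in every fixed rank, but we have not determined its exponent. Two questions remain.
\begin{itemize}
\item Can the exponent in Theorem~\ref{th:all} be made independent of $r$? Corollary~\ref{cor:cube} achieves this for special alphabet sizes. Our proof for general sizes loses $p^{O(r^2)}$ both in the pieces $L_F$ and in the translated subarrays.
\item What is the best exponent in Theorem~\ref{th:graph}? It lies between $1$ and $9.27$. In our argument, $4.27$ of it comes from the sieve (S1), and a further $1$ from the passage from even to odd orders.
\end{itemize}

\end{document}
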